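\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{algorithmicx}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}

\begin{document}
\title{Finding Independent Transversals at the Exact Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Haxell, an $n$-vertex graph with $m$ vertex classes has either an independent transversal or a set $\cB$ of classes dominated by at most $2(|\cB|-1)$ vertices. Graf and Haxell made this algorithmic for $r$-claw-free graphs, with $2+\epsilon$ in place of $2$, where $r$ and $\epsilon$ are fixed. We remove both restrictions: in every graph, one of the two exact outcomes can be found in time $m^{O(\log m)}n^{O(1)}$. If a fixed loss $\epsilon$ is allowed, time $m^{O(\log\log n)}n^{O(1)}$ suffices. We also show that, for each fixed maximum degree $\Delta$, an independent transversal can be found in polynomial time when the classes have the optimal size $2\Delta$.
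\end{abstract}

\section{Introduction}

Let $G$ be a graph on $n$ vertices, partitioned into nonempty classes $V_1,\dots,V_m$. An {\it independent transversal} (IT) is an independent set with exactly one vertex in each class. Many problems on colourings, matchings and allocations reduce to finding an IT, and a standard tool for them is the following theorem of Haxell~\cite{H95,H01}.

\begin{theorem}\label{maxdeg}
If $G$ has maximum degree $\Delta$ and every class has at least $2\Delta$ vertices, then $G$ has an IT.
\end{theorem}

Szab\'o and Tardos~\cite{ST} showed that $2\Delta-1$ vertices do not suffice. Behind Theorem~\ref{maxdeg} is a statement about domination. For a set $\cB$ of classes, let $V(\cB)$ be their union. A set $D\subseteq V(G)$ {\it dominates} $\cB$ if every vertex of $V(\cB)$ has a neighbour in $D$.

\begin{theorem}[\cite{H95,H01}]\label{dom}
Either $G$ has an IT, or some set $\cB$ of classes is dominated by at most $2(|\cB|-1)$ vertices.
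\end{theorem}

The dominating set in the proof has a special form, which matters in applications.

\begin{definition}
A {\it constellation} for $\cB$ is an induced subgraph of $G[V(\cB)]$ whose components are stars, each with a centre and at least one leaf, such that the leaves form an IT of $|\cB|-1$ classes of $\cB$.
\end{definition}

Haxell's proof gives only an exponential algorithm. Algorithms based on the Local Lemma reach class size $4\Delta-1$~\cite{Har16}. Building on work of Annamalai~\cite{Ann} on hypergraph matchings, Graf and Haxell came much closer to the existence theorems. Call $G$ {\it $r$-claw-free} if no vertex has $r$ independent neighbours in distinct classes.

\begin{theorem}[\cite{GH}]\label{GH}
For fixed $r$ and $\epsilon>0$, there is a polynomial-time algorithm that finds, in any $r$-claw-free graph, either an IT or a set $\cB$ dominated by a set $D$ with $|D|<(2+\epsilon)(|\cB|-1)$. In the second case $D$ contains a constellation $K$ for some $\cB_0\supseteq\cB$, and $|D\setminus V(K)|<\epsilon(|\cB|-1)$.
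\end{theorem}

The exponent obtained in~\cite{GH} grows polynomially with $r/\epsilon$. Theorem~\ref{GH} handles classes of size $2\Delta+1$ when $\Delta$ is fixed. Graf, Harris and Haxell~\cite{GHH} extended this to size $(2+\epsilon)\Delta$ for arbitrary $\Delta$ and fixed $\epsilon$, and Harris~\cite{Har19} derandomised their algorithm. The recent reconfiguration algorithm of Hajebi and Haxell~\cite{HH} again requires $r$ and $\epsilon$ to be fixed. Graf and Haxell asked whether the claw-free condition is essential, and remarked that the dependence on $\epsilon$ seems unavoidable. To our knowledge, no subexponential algorithm was known for Theorem~\ref{maxdeg} or Theorem~\ref{dom} as they stand.

Our main theorem needs no hypothesis on $G$ and has no error term. All our algorithms are deterministic.

\begin{theorem}\label{main}
There is an algorithm that takes any vertex-partitioned graph $G$ and finds, in time $m^{O(\log m)}n^{O(1)}$, either:
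\begin{enumerate}
\item an IT of $G$, or
\item a set $\cB$ of classes and a set $D$ dominating $\cB$ with $|D|\le2(|\cB|-1)$. Moreover $D=V(K)$ for a constellation $K$ for some $\cB_0\supseteq\cB$.
\end{enumerate}
\end{theorem}

A set $D$ dominates at most $\Delta|D|$ vertices, so we obtain the following.

\begin{corollary}\label{quasi}
The IT in Theorem~\ref{maxdeg} can be found in time $m^{O(\log m)}n^{O(1)}$, where the implied constants do not depend on $\Delta$.
\end{corollary}

If we accept the loss of $\epsilon$, then general graphs can be handled in nearly polynomial time. The same method gives Theorem~\ref{GH} with an exponent that is only logarithmic in $r$.

\begin{theorem}\label{near}
There is an algorithm that takes $0<\epsilon\le1$ and any vertex-partitioned graph $G$, and finds either an IT or a set $\cB$ dominated by a set $D$ with $|D|<(2+\epsilon)(|\cB|-1)$. It runs in time
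$$m^{O(\epsilon^{-1}\log(c/\epsilon))}\,n^{O(1)},\qquad\text{where }c=3\lceil\log_2n\rceil.$$
If it is also given $r\ge2$ such that $G$ is $r$-claw-free, then this bound holds with $c=r$, and the output has all the properties in Theorem~\ref{GH}.
\end{theorem}

Finally, for bounded degree we reach both polynomial time and the optimal class size.

\begin{theorem}\label{bounded}
For every fixed $\Delta\ge1$ there is a polynomial-time algorithm that finds an IT in any graph of maximum degree at most $\Delta$ whose classes have size at least $2\Delta$.
\end{theorem}

The strongest statement one could hope for is Theorem~\ref{main} with polynomial running time, and we do not settle whether it holds. We also note that, as in Theorem~\ref{GH}, our dominating sets may have vertices outside $V(\cB)$, whereas Haxell's existence proof gives one inside. The applications below are unaffected by this.

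Section~\ref{over} outlines the proofs and credits the ideas they use. Section~\ref{prelims} contains preliminaries. The algorithms for Theorems~\ref{main} and~\ref{near} are stated in Section~\ref{algs} and analysed in Section~\ref{analysis}. Theorem~\ref{bounded} is proved in Section~\ref{degree}. We give applications in Section~\ref{apps} and open questions in Section~\ref{concl}.

\section{Setup and Overview}\label{over}

We assume $m\ge2$. Edges inside classes do not affect ITs and may be deleted in advance, but only Section~\ref{degree} requires this. We write $A(v)$ for the class of $v$, and $A(W)$ for the set of classes that meet $W$. The set $N(W)$ consists of all vertices with a neighbour in $W$, so it may intersect $W$.

A {\it partial independent transversal} (PIT) is an independent set $M$ with at most one vertex in each class. Put $N_M(W)=N(W)\cap M$. The vertices of $N_M(v)$ are the {\it blockers} of $v$, and $v$ is {\it free} if it has none. To {\it swap in} a free vertex $v$ is to replace the vertex of $M$ in $A(v)$ by $v$.

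Each algorithm starts with $M=\emptyset$ and works in $m$ stages. A stage takes a class $A$ disjoint from $M$, called the {\it root}, and changes $M$ until $M$ meets $A$ as well as all the classes it met before.

Haxell's proof does this by growing a constellation whose leaves are in $M$. An undominated vertex in one of its classes either has blockers and becomes a new centre, or is free and can replace a leaf. The numbers of blockers of the centres behave like the digits of a counter, and there may be about $m$ digits. Our three results shorten this counter in different ways.

\begin{enumerate}
\item For Theorem~\ref{main}, we distinguish centres by their number of blockers. A centre with one blocker needs no digit, since it becomes free when that blocker is replaced. A centre with $d\ge2$ blockers adds $d$ classes but only $d+1$ dominating vertices, and so creates slack in the bound $2(|\cB|-1)$. We spend the existing slack to collect many such centres at once, and this multiplies the slack by $4/3$. Thus $O(\log m)$ levels of recursion suffice. Pol\'a\v cek and Svensson~\cite{PS} similarly leave ``fat'' edges out of the depth of their quasi-polynomial local search for fair allocation. There the growth comes from an assumed error term, and here it comes from the stars themselves.

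\item For Theorem~\ref{near}, we update many classes at once, following the lazy updates of~\cite{AKS,Ann,GH}. The obstacle in a general graph is that one vertex of $M$ may block a whole batch of centres. Multiplicative weights and the greedy set cover argument let us choose batches in which it blocks only $O(\log n)$ of them.

\item For Theorem~\ref{bounded}, we use the fact that extremal examples are built from copies of $K_{\Delta,\Delta}$~\cite{AHHS,BKO}. We first simplify these components. In the other components, an exchange of centres, of the kind used in~\cite{HS,BKO}, forces two dominating vertices to share a neighbour. We build this exchange into a local search, where it supplies the slack that would otherwise have to be assumed.
\end{enumerate}

\section{Preliminaries}\label{prelims}

Fix a PIT $M$ and a root $A$. For $X\subseteq V(G)$, define
$$D(X)=X\cup N_M(X),\qquad \cB(X)=\{A\}\cup A(N_M(X)),\qquad s(X)=|N_M(X)|-|X|.$$

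\begin{definition}
A {\it frame} is an independent set $X\subseteq V(\cB(X))$ such that every vertex of $X$ has a blocker, and no vertex of $M$ has two neighbours in $X$. We call $s(X)$ its {\it slack}.
\end{definition}

The empty set is a frame. If $X$ is a frame, then $D(X)$ induces a constellation for $\cB(X)$, we have $0\le s(X)<m$, and
\begin{equation}\label{size}
|D(X)|=2(|\cB(X)|-1)-s(X).
\end{equation}
If in addition $v\in V(\cB(X))$ has a blocker but no neighbour in $D(X)$, then $v\notin X$ and $X\cup\{v\}$ is a frame.

The next lemma is used only for Theorem~\ref{near}. Put $\nu=\lceil\log_2n\rceil$.

\begin{lemma}\label{light}
Let $U\subseteq V(G)$, let $k\ge0$ be an integer, and let $w$ be a positive weight function on $M$. In polynomial time we can find either a vertex $x\in U$ with $k\,w(N_M(x))\le\nu\,w(M)$, or a set $S\subseteq M$ with $|S|\le k$ and $U\subseteq N(S)$.
\end{lemma}
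\begin{proof}
If $U=\emptyset$, take $S=\emptyset$. Otherwise, suppose there is no such $x$. Then $k>\nu$. By averaging with respect to $w$, for every nonempty $U'\subseteq U$ some vertex of $M$ has more than $\nu|U'|/k$ neighbours in $U'$. So $k$ greedy choices leave fewer than $n(1-\nu/k)^k\le1$ vertices of $U$ undominated.
\end{proof}

\section{Algorithms}\label{algs}

Both procedures below treat $M$ as a global variable. The instruction {\bf halt} ends the entire algorithm with the stated output.

\subsection{FreeOne}

FreeOne takes a frame $X$ and looks for a free vertex in $V(\cB(X))$ with no neighbour in $X$. It extends $X$ by a set $Z$ of new centres. The class of a new leaf is searched, or {\it open}, only if the centre of that leaf has no other blocker.

\begin{algorithmic}[1]
\Function{FreeOne}{$X$}
\State $\cB:=\cB(X)$, \ $s:=s(X)$, \ $Z:=\emptyset$
\Loop
  \State $Z_1:=\{z\in Z:|N_M(z)|=1\}$, \ $Z_2:=Z\setminus Z_1$, \ $\cO:=\cB\cup A(N_M(Z_1))$
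  \If{$|Z_2|+|N_M(Z_2)|>s$}
    \State $v:=\text{FreeOne}(X\cup Z)$
  \ElsIf{$D(X\cup Z)$ dominates $\cO$}
    \State {\bf halt} with output $(\cO,D(X\cup Z))$
  \Else
    \State choose $v\in V(\cO)$ with no neighbour in $D(X\cup Z)$
  \EndIf
  \If{$v$ has a blocker} $Z:=Z\cup\{v\}$ \EndIf
  \While{$v$ is free}
    \If{$A(v)\in\cB$} \Return $v$ \EndIf
    \State let $y$ be the vertex of $M$ in $A(v)$, and let $z$ be the neighbour of $y$ in $Z$
    \State swap in $v$, and set $v:=z$
  \EndWhile
\EndLoop
\EndFunction
\end{algorithmic}

A stage of the algorithm in Theorem~\ref{main} calls $\text{FreeOne}(\emptyset)$ and adds the returned vertex to $M$.

\subsection{FreeMany}

Fix $0<\epsilon\le1$ and put $\gamma=\epsilon^2/200$. FreeMany takes a set $\cB$ of classes containing $A$, and a set $D$ of vertices, such that
\begin{equation}\label{pre}
M\cap V(\cB)\subseteq D\qquad\text{and}\qquad|D|\le(2+\epsilon/2)(|\cB|-1).
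\end{equation}
It uses the parameters $b=|\cB|$, $k=\lfloor\epsilon(b-1)/24\rfloor$ and $h=\lceil\gamma b\rceil$. These satisfy
\begin{equation}\label{par}
2h-2\le\epsilon(k+1)/2,\qquad 2h-2\le k,\qquad k\le9h/\epsilon,\qquad k+1\ge\epsilon b/48.
\end{equation}
The first inequality is trivial for $b=1$, and otherwise follows from $2h-2<2\gamma b\le\epsilon^2(b-1)/50$. The second follows from the first because $h$ and $k$ are integers. The last two are immediate.

\begin{algorithmic}[1]
\Function{FreeMany}{$\cB,D$}
\State $X:=\emptyset$
\Loop
  \State choose a batch $P$ as described below, and set $X:=X\cup P$
  \While{$|N_M(X)|>k$ and $X$ has fewer than $h$ free vertices}
    \State $W:=\text{FreeMany}(\cB\cup A(N_M(X)),\ D\cup X\cup N_M(X))$
    \If{$|W\cap V(\cB)|\ge h$} \Return $W\cap V(\cB)$ \EndIf
    \State swap in all vertices of $W\setminus V(\cB)$
  \EndWhile
  \If{$X$ has at least $h$ free vertices} \Return these vertices \EndIf
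  \State prune $P$ as described below
\EndLoop
\EndFunction
\end{algorithmic}

{\it Choosing a batch.} Start with $P=\emptyset$ and add $h$ vertices, one at a time. At each step put
$$\cB^*=\cB\setminus A(X\cup P),\qquad D^*=D\cup X\cup N_M(X)\cup P,\qquad U=V(\cB^*)\setminus N(D^*).$$
Apply Lemma~\ref{light} with the weights $w(y)=2^{|N(y)\cap P|}$. If it gives a vertex $x$, add $x$ to $P$. If it gives a set $S$, {\bf halt} with output $(\cB^*,D^*\cup S)$.

In the {\it claw-free version}, the batch has size $\min\{h,\lceil(k+1)/r\rceil\}$ instead. At each step we put $S=N_M(P)$ and add any vertex of $U\setminus N(S)$. If there is none, we halt with output $(\cB^*,D^*\cup S)$. Here too $|S|\le|P|(r-1)\le k$.

{\it Pruning.} Join two vertices of $P$ if they have a common blocker. If the resulting graph has average degree $\bar d$, then the minimum-degree greedy algorithm finds an independent set of size at least $|P|/(1+\bar d)$. Remove the other vertices of $P$ from $X$. In the claw-free version nothing is removed.

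A stage of the algorithm in Theorem~\ref{near} calls $\text{FreeMany}(\{A\},\emptyset)$ and adds the returned vertex to $M$.

\section{Analysis}\label{analysis}

\begin{lemma}\label{one}
Let $X$ be a frame. Then $\mathrm{FreeOne}(X)$ either halts with outcome (2) of Theorem~\ref{main}, or returns a free vertex of $V(\cB(X))$ with no neighbour in $X$. In the second case $M$ is still a PIT meeting the same classes, and $N_M(X)$ is unchanged. The main loop runs at most $m^2$ times, and each call in line 6 is on a frame $X'$ with $s(X')+1\ge\frac43(s(X)+1)$.
\end{lemma}
\begin{proof}
We use downward induction on $s=s(X)$. We show that the following hold at the start of each iteration of the main loop.
\begin{enumerate}
\item[(a)] $X\cup Z$ is a frame, $M$ is a PIT meeting the original classes, and $N_M(X)$ is unchanged.
\item[(b)] Each $z\in Z$ lies in a class of $\cB$, or in the class of the blocker of a vertex of $Z_1$ that entered $Z$ before $z$.
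\end{enumerate}
Both are true initially. Assume that they hold now, and put $q=|Z_2|+|N_M(Z_2)|$.

Suppose first that $q>s$. Since $d-1\ge(d+1)/3$ for $d\ge2$, we have
$$s(X\cup Z)=s+\sum_{z\in Z_2}\bigl(|N_M(z)|-1\bigr)\ge s+\frac q3\ge s+\frac{s+1}3.$$
This is the stated bound on the slack, and the induction hypothesis applies to line 6. If instead $q\le s$, then~(\ref{size}) gives
$$|D(X\cup Z)|=2(|\cB|-1)-s+2|Z_1|+q=2(|\cO|-1)-s+q\le2(|\cO|-1).$$
So line 8 gives outcome (2), with $\cB_0=\cB(X\cup Z)$.

If the algorithm has not halted, it now has a vertex $v\in V(\cB(X\cup Z))$ with no neighbour in $D(X\cup Z)$. If $v$ has a blocker, then it was chosen in line 10. Hence $v\in V(\cO)$, and adding it to $Z$ preserves (a) and (b).

Suppose that $v$ is free. If $A(v)\in\cB$, then $v$ is returned correctly. Otherwise the vertex $y$ of $M$ in $A(v)$ lies in $N_M(Z)$, and has a unique neighbour $z\in Z$. Swapping in $v$ removes $y$ and gives no vertex of $X\cup Z$ a new blocker. There are two cases.

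If $z\in Z_2$, then $z$ still has a blocker and the iteration ends. The class $A(y)$ was not in $\cO$, so by (b) it contains no vertex of $X\cup Z$. Hence (a) and (b) still hold.

If $z\in Z_1$, then $z$ is now free. By (b), either $A(z)\in\cB$, or swapping in $z$ frees an earlier vertex of $Z_1$. No new blockers arise, because $X\cup Z$ is independent. Continuing in this way, the while loop reaches a free vertex of $Z$ in a class of $\cB$, and returns it. No vertex of $N_M(X)$ has been removed, so the conclusion holds.

Finally, each iteration except the last either adds a vertex to $Z$ or removes a blocker of a vertex of $Z$. At most $m-1$ vertices are added. Each starts with at most $m-1$ blockers and never gains one. So there are at most $m^2$ iterations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{one}, each stage either gives outcome (2) or finds a free vertex in $A$. The quantity $s(X)+1$ equals $1$ in the first call, grows by a factor of at least $4/3$ at each level, and never exceeds $m$. So the recursion has depth at most $\log_{4/3}m$, and a stage makes at most $2m^{2\log_{4/3}m}\le2m^{5\log_2m}$ calls. Apart from its recursive calls, each call takes time $n^{O(1)}$.
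\end{proof}

We turn to FreeMany. Call an iteration of its outer loop a {\it round}.

\begin{lemma}\label{many}
Assume~(\ref{pre}). Then $\mathrm{FreeMany}(\cB,D)$ either halts with a pair $(\cB^*,D')$ such that $D'$ dominates $\cB^*$ and $|D'|<(2+\epsilon)(|\cB^*|-1)$, or returns an independent set of at least $h$ free vertices that lie in distinct classes of $\cB$ and have no neighbours in $D$. Throughout, $M$ remains a PIT meeting the same classes, $M\cap V(\cB)$ is unchanged, and no vertex entering $M$ has a neighbour in $D$.

There are at most $R=100c^2/\epsilon^2+1$ rounds. Each execution of line 8 multiplies $|N_M(X)|$ by less than $1-\gamma$.
\end{lemma}
\begin{proof}
We use downward induction on $b$. By construction, $X$ is independent, its vertices lie in distinct classes of $\cB$, and it has no neighbours in $D$. In particular $N_M(X)$ is disjoint from $V(\cB)$. We claim that at the start of each round,
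\begin{equation}\label{inv}
\text{no vertex of $M$ has two neighbours in $X$},\qquad|N_M(X)|\le k,\qquad|X|\le k+h-1.
\end{equation}
This holds initially. Assume that it holds at the start of some round.

{\it The batch.} While a vertex is being chosen, $|X\cup P|\le k+2h-2\le2k$ by~(\ref{par}). If $b=1$, then $D=X=P=\emptyset$, $k=0$ and $U=A$, so the algorithm does not halt here. If it halts with $b\ge2$, then $D^*\cup S$ dominates $\cB^*$, and
$$|D^*\cup S|\le(2+\epsilon/2)(b-1)+4k<(2+\epsilon)(b-1)-6k\le(2+\epsilon)(|\cB^*|-1).$$
The strict inequality holds because $10k<\epsilon(b-1)/2$.

Suppose that the batch is completed. Then each vertex of $M$ has at most $c$ neighbours in $P$. This is clear in the claw-free version, and also when $k=0$, since then $h=1$. Otherwise $h\le k$ by~(\ref{par}), and each step multiplies $w(M)$ by at most $1+\nu/k$. So finally $w(M)\le me^{\nu}$, and $|N(y)\cap P|\le\log_2(me^\nu)\le3\nu=c$ for each $y\in M$.

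{\it The while loop.} Write $Y=N_M(X)$. In line 6 we have $|Y|\ge k+1$, so~(\ref{par}) gives
$$|X|\le(k+1)+(2h-2)\le(1+\epsilon/2)|Y|.$$
Thus the recursive call satisfies~(\ref{pre}), and it has $b+|Y|$ classes. By induction it leaves $Y$ unchanged, and if it returns then $|W|\ge\gamma(b+|Y|)$. If at least $h$ vertices of $W$ lie in $V(\cB)$, they are a correct answer. Otherwise fewer than $\gamma b$ do, so more than $\gamma|Y|$ lie in classes of $A(Y)$. Swapping these in removes more than $\gamma|Y|$ blockers of $X$ and creates none. It does not affect $V(\cB)$, and the new vertices of $M$ have no neighbours in $D$.

{\it The end of the round.} A return in line 9 is correct. In line 10 we have $|N_M(X)|\le k$, and fewer than $h$ vertices of $X$ are free. The vertices of $P$ were chosen to share no blocker with the older vertices of $X$. So after pruning no blocker is shared at all, and at most $k$ vertices of $X$ are blocked. This restores~(\ref{inv}).

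In the general version, the graph used for pruning has at most $k\binom c2$ edges. So at least $h/(1+kc^2/h)\ge\epsilon h/(10c^2)$ vertices of $P$ are kept. Since $|X|<k+h\le10h/\epsilon$ at the start of every round, there are at most $R$ rounds. In the claw-free version the whole batch is kept, and $(k+h)/|P|\le\max\{10/\epsilon,2r\}$, which gives the same bound with $c=r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{near}]
Correctness follows from Lemma~\ref{many}. Apart from its recursive calls, each call takes polynomial time, so it suffices to count calls. Put $\delta=\epsilon/48$ and choose $a=O(\epsilon^{-1}\log(c/\epsilon))$ such that $(1+\delta)^{a-1}\ge4R/(\delta\gamma)$. We show by downward induction that a call with $b$ classes generates at most $(m/b)^a$ calls, counting itself.

This is clear if it makes no recursive call. Otherwise $m\ge(1+\delta)b$ by~(\ref{par}), and so $(m/b)^a\ge2$. Number the recursive calls of one round backwards, starting from $j=0$. By Lemma~\ref{many} and~(\ref{par}), the $j$th has at least $b(1+\delta(1+\gamma)^j)$ classes. The total number of calls is therefore at most
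$$1+R\Bigl(\frac mb\Bigr)^a\sum_{j\ge0}\bigl(1+\delta(1+\gamma)^j\bigr)^{-a}\le1+\Bigl(\frac mb\Bigr)^a\frac{2R}{\delta\gamma(1+\delta)^{a-1}}\le\Bigl(\frac mb\Bigr)^a.$$

It remains to find the constellation when the claw-free version halts. Let $X^*$ be the union of the sets $X$ of all active calls and the unfinished batch. The dominating set that is output equals $X^*\cup N_M(X^*)$. The set $X^*$ is independent, and no vertex of $M$ has two neighbours in it. So removing its free vertices leaves a constellation $K$ for $\cB(X^*)\supseteq\cB^*$.

Let $b$ and $k$ be the parameters of the last call. That call contributes at most $2k$ free vertices. Each earlier active call contributes at most $h-1\le\epsilon|N_M(X)|/4$, in terms of its own $h$ and $X$, and these sets $N_M(X)$ have total size $b-1$. Hence at most $\epsilon(b-1)/4+2k\le\epsilon(b-1)/3$ vertices lie outside $K$. This is less than $\epsilon(|\cB^*|-1)$, because $|\cB^*|-1\ge\frac{11}{12}(b-1)>0$.
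\end{proof}

\section{Bounded Degree}\label{degree}

In this section we prove Theorem~\ref{bounded}. All constants depend only on $\Delta$. By deleting vertices and edges, we may assume that every class is an independent set of size exactly $2\Delta$.

\subsection{Complete Bipartite Components}

Call a component of $G$ {\it full} if it is a copy of $K_{\Delta,\Delta}$, and call its two parts {\it sides}. The next lemma combines cycle cancelling, as used by Bansal and Sviridenko~\cite{BS}, with the reverse of a construction of Haxell and Wdowinski~\cite{HW}.

\begin{lemma}\label{reduce}
The problem reduces in polynomial time to the case in which, for every set $\cB$ of classes, $V(\cB)$ contains at most $|\cB|/2$ full components.
\end{lemma}
\begin{proof}
Let $J$ be the bipartite graph that joins each side to the classes it meets. We apply two operations.

Suppose that $J$ has a cycle $C_1S_1C_2S_2\cdots C_tS_t$, where the $C_j$ are classes and the $S_j$ are sides. Let $a=\min_j|S_j\cap C_j|$. For each $j$, move $a$ vertices of $S_j$ from $C_j$ to $C_{j+1}$, with indices modulo $t$. The classes keep their sizes and stay independent, and $J$ loses an edge and gains none. All vertices of a side have the same neighbourhood. So an IT for the new partition gives one for the old: replace each chosen vertex that was moved by a vertex of the same side that was originally in the required class.

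Suppose that a side $P$ lies within one class $V_i$. Let $Q$ be the opposite side, which is disjoint from $V_i$, and fix a bijection $\phi\colon Q\to V_i\setminus P$. Delete $P\cup Q$, abolish the class $V_i$, and put each $\phi(q)$ into the class that contained $q$. Delete any edges that now lie inside classes. Consider an IT of the new instance. If it contains no vertex $\phi(q)$, add a vertex of $P$. Otherwise, replace each $\phi(q)$ in it by $q$, and then put one of the replaced vertices back to represent $V_i$. In both cases we get an IT of the old instance.

The first operation decreases $|E(J)|\le n$ and the second decreases $m$, so after polynomially many steps neither applies. Then $J$ is a forest in which every side has degree at least $2$. If $V(\cB)$ contains $f$ full components, then their sides and the classes of $\cB$ span at least $4f$ edges of $J$. Hence $4f\le2f+|\cB|$.
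\end{proof}

From now on we assume the conclusion of Lemma~\ref{reduce}. We describe one stage, with PIT $M$ and root $A$. Put $\rho=22\Delta$. The parameter $L=O(\log m)$ will be fixed in Lemma~\ref{growth}.

\subsection{Gadgets and Positions}

A {\it link} is a pair $(x,y)$ such that $y$ is the only blocker of $x$. Its {\it arc} goes from the class $A(y)$ to the class $A(x)$. A {\it linkage} is a set $F$ of at most $2\rho+1$ links that form an induced matching in $G$, and whose arcs contain no directed cycle.

\begin{definition}
A {\it gadget} consists of a linkage $F$, a vertex $t\notin M$ called the {\it tip}, and a {\it depth} $d\in\{1,\dots,L\}$. It has one of three types.
\begin{enumerate}
\item A {\it star} has $F=\emptyset$. Its {\it rank} is $3d$.
\item A {\it probe} has a distinguished link $(x,y)\in F$ and a further vertex $u$, called its {\it spare}. The only neighbour of $t$ in $V(F)$ is $y$, and the only neighbour of $u$ in $V(F)\cup\{t\}$ is $x$. Its rank is $3d-1$.
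\item In a {\it switch}, $t$ has no neighbour in $V(F)$, but has a common neighbour with some vertex of $V(F)$. Its rank is $3d-2$.
\end{enumerate}
\end{definition}

The spare of a probe is not in $M$, because it is adjacent to $x$ and differs from $y$.

For a gadget $g$, let $Z_g$ be the independent set formed by the tip and the first vertices of the links. Put $D_g=Z_g\cup N_M(Z_g)$. The blockers of the tip that are not in $V(F)$ are {\it outer}, and $g$ is {\it clear} if it has no outer blocker. If $g$ is not clear, then $|Z_g|\le|N_M(Z_g)|$, and every vertex of $D_g$ has a neighbour in $D_g$.

We say that $g$ {\it owns} the classes in $A(N_M(Z_g))$. A {\it base} of $g$ is a class that contains a vertex of $Z_g$ or the spare, but not the second vertex of any link of $F$.

\begin{definition}
A {\it position} is a set of gadgets with the following properties.
\begin{enumerate}
\item[(P1)] The sets $D_g$ are pairwise disjoint, and no edge joins two of them.
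\item[(P2)] Every base of a gadget $g$ has smaller depth than $g$. Here $A$ has depth $0$, an owned class has the depth of its owner, and all other classes have infinite depth.
\item[(P3)] The spare of a probe $g$ has no neighbour in $D_{g'}$ for any gadget $g'$ of smaller rank.
\item[(P4)] At most one gadget is clear.
\end{enumerate}
\end{definition}

A gadget is a {\it child} of the owners of its bases, and {\it descendants} are defined accordingly. A child has greater depth, and hence greater rank, than its parent.

A new gadget $g$ is {\it admissible} if its bases have smaller depth than $g$, and neither $Z_g$ nor the spare of $g$ has a neighbour in $D_{g'}$ for any gadget $g'$ in the position with $\mathrm{rank}(g')\le\mathrm{rank}(g)$. To {\it insert} $g$, we delete every gadget $g'$ of greater rank for which $D_{g'}$ is within distance $2$ of $D_g$ in $G$, together with its descendants, and then add $g$.

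If the position has a clear gadget $g$, we define its {\it route} as follows. Start at the class $C_1$ of the tip. As long as $C_i$ contains the second vertex of a link $(x_i,y_i)$ of some gadget in the position, move to $C_{i+1}=A(x_i)$. Linkages are acyclic, and the route can leave a gadget only through a base, which has smaller depth. So the route repeats no class. It ends either at $A$, or at the class of an outer blocker $y^*$ of some gadget $g^*$. In the second case, $g$ and all gadgets whose links were used are descendants of $g^*$.

\subsection{The Local Search}

We start from the empty position and repeatedly make one of the following moves.
\begin{enumerate}
\item[(M1)] If no gadget is clear, insert any admissible star or probe.
\item[(M2)] If there is a clear probe whose route does not use its distinguished link $(x,y)$, insert the switch of the same depth with linkage $(F\setminus\{(x,y)\})\cup\{(t,y)\}$ and tip $u$.
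\item[(M3)] If there is any other clear gadget, let $t$ be its tip and let $(x_1,y_1),\dots,(x_j,y_j)$ be the links on its route. Put $t,x_1,\dots,x_j$ into $M$, removing the old vertices of $M$ in their classes. If the route ends at $A$, the stage is complete. Otherwise delete all descendants of $g^*$.
\end{enumerate}

\begin{lemma}\label{valid}
After each move $M$ is a PIT that meets all the classes it met before. Unless the stage is complete, the result is a position.
\end{lemma}
\begin{proof}
We first check that (M2) describes an admissible switch. The pair $(t,y)$ is a link because the probe is clear, and the new links form an induced matching. A directed cycle would have to lead from $A(t)$ to $A(y)$ along old arcs, and then the route would use $(x,y)$. The vertex $u$ has no neighbour in the new linkage, and $x$ is a common neighbour of $u$ and $y$. Every base of the switch is a base of the probe. Admissibility now follows from (P1)--(P3). The insertion deletes the probe, whose rank is greater.

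Now consider the insertion of $g$ in (M1) or (M2), and let $g'$ be an old gadget that survives. Then $g'$ is not clear, which gives (P4). If $g'$ has greater rank than $g$, then $D_{g'}$ is at distance more than $2$ from $D_g$. This gives (P1) for the two gadgets, and (P3) for the spare of $g'$, which is adjacent to $D_{g'}$.

If $\mathrm{rank}(g')\le\mathrm{rank}(g)$, then $Z_g$ has no neighbour in $D_{g'}$. A vertex of $N_M(Z_g)$ with a neighbour in $Z_{g'}$ would lie in $D_{g'}$, so there is no such vertex. Hence no edge joins $D_g$ to $D_{g'}$. The two sets are then disjoint, since every vertex of $D_{g'}$ has a neighbour in $D_{g'}$. Property (P3) for $g$ is part of admissibility. The owners of the bases of $g$ have smaller rank than $g$, so they survive. Every other deletion takes all descendants with it, so (P2) holds.

In (M3), the vertices $t,x_1,\dots,x_j$ are independent and lie in distinct classes. All their blockers are among $y_1,\dots,y_j$, which are removed. So $M$ is a PIT as claimed. Suppose that the route does not end at $A$. Apart from $y^*$, every vertex that enters or leaves $M$ belongs to a deleted gadget. By (P1), the surviving gadgets are unchanged, except that $g^*$ loses the outer blocker $y^*$. The children of $g^*$ and the old clear gadget are gone, so (P1)--(P4) hold.
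\end{proof}

\begin{lemma}\label{potential}
There is a constant $\beta$ such that a stage makes $O(n\beta^{3L})$ moves.
\end{lemma}
\begin{proof}
Gadgets have bounded size, $G$ has bounded degree, and the sets $D_g$ are disjoint. So there is a constant $C\ge1$ such that each gadget has at most $C$ children, and at most $C$ sets $D_{g'}$ are within distance $2$ of a gadget being inserted. Put $\beta=4(\Delta+1)C$. Let $o(g)\le\Delta$ be the number of outer blockers of $g$, and define
$$\Phi=\sum_g\bigl(\Delta+1-o(g)\bigr)\beta^{-\mathrm{rank}(g)}.$$
A move that does not complete the stage either inserts a gadget, say of rank $p$, or removes an outer blocker from a gadget of rank $p$. This adds at least $\beta^{-p}$ to $\Phi$. It also deletes at most $C$ gadgets of rank greater than $p$, together with their descendants. This subtracts at most
$$(\Delta+1)\sum_{j\ge1}C^j\beta^{-p-j}\le\beta^{-p}/2.$$
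So $\Phi$ increases by at least $\beta^{-3L}/2$, and always $0\le\Phi\le(\Delta+1)n$.
\end{proof}

It remains to show that the search cannot get stuck.

\begin{lemma}\label{growth}
For a suitable $L=O(\log m)$, a move is available in every position.
\end{lemma}
\begin{proof}
Suppose that no gadget is clear, and that no star or probe is admissible. Let $\cB_d$ be the set of classes of depth at most $d$, and put $b_d=|\cB_d|$. Let $D_d$ be the union of the sets $D_g$ over gadgets of depth at most $d$. Then $|D_d|\le2(b_d-1)$, and every vertex of $D_d$ has a neighbour in $D_d$.

For $1\le d\le L$, the set $D_d$ dominates $\cB_{d-1}$. Indeed, an undominated vertex would lie outside $M$, and would be the tip of an admissible star of depth $d$. Define
$$\omega_d=2\Delta(b_d-1)-|N(D_d)|\qquad\text{and}\qquad\lambda_d=|N(D_d)\setminus V(\cB_{d-1})|.$$
Both are nonnegative. Since $|N(D_d)|=2\Delta b_{d-1}+\lambda_d$, we have
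\begin{equation}\label{balance}
\omega_d+\lambda_d=2\Delta(b_d-b_{d-1}-1).
\end{equation}
In particular $b_d\ge d+1$.

\begin{claim}\label{expand}
There is a constant $0<\eta\le1/10$ such that $b_{\ell+\rho}>(1+\eta)b_\ell$ whenever $3\le\ell\le L-\rho$.
\end{claim}

With $L=3+\rho\lceil\log_{1+\eta}m\rceil$, the claim gives $b_L>m$, a contradiction. So it suffices to prove the claim. Put $e=\ell+\rho$ and $b=b_\ell\ge4$, and suppose that $b_e\le(1+\eta)b$. We will construct an admissible probe.

By~(\ref{balance}), $\omega_e\le2\Delta\eta b$. Call a vertex {\it wasteful} if it has at least two neighbours in $D_e$, or if it lies in $D_e$ and has degree less than $\Delta$. There are at most $\Delta|D_e|-|N(D_e)|\le\omega_e$ wasteful vertices.

Call a star with exactly one blocker a {\it pair}, and write it as $(x,y)$ with tip $x$ and blocker $y$. Every other gadget $g$ has two vertices of $D_g$ with a common neighbour. For a star or a probe the tip is such a neighbour, and for a switch this holds by definition. So at most $\Delta\omega_e$ gadgets of depth at most $e$ are not pairs. Call a class {\it bad} if it contains a wasteful vertex or is owned by one of these gadgets. There are $O(\eta b)$ bad classes.

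Join two classes if $G$ has an edge between them. The resulting graph $\Gamma$ has maximum degree at most $2\Delta^2$. So we can choose $\eta$, depending only on $\Delta$, such that at most $b/20$ classes are within distance $\rho+2$ of a bad class in $\Gamma$. Each of the other classes in $\cB_\ell\setminus\{A\}$ is owned by a pair, and we call these pairs {\it good}. There are at least $b-1-b/20$ good pairs. If $(x,y)$ is good, then no vertex of $N(x)\cup N(y)$ is wasteful, and this set includes $x$ and $y$.

Call a good pair $(x,y)$ of depth $d$ {\it long} if some $v\in N(x)\cup N(y)$ lies outside $V(\cB_{d+\rho-1})$. Such a vertex $v$ is counted by each of $\lambda_d,\dots,\lambda_{d+\rho}$. It has only one neighbour in $D_e$, so different long pairs give different vertices $v$. By~(\ref{balance}), $\sum_{j\le e}\lambda_j\le2\Delta b_e$. Hence there are at most $2\Delta b_e/\rho\le b/10$ long pairs.

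If a good pair is not long and lies in a full component, then that component is contained in $V(\cB_e)$. By (P1), no full component contains two pairs. So by Lemma~\ref{reduce} there are at most $b_e/2\le11b/20$ such pairs. Since
$$b-1-\frac b{20}-\frac b{10}-\frac{11b}{20}=\frac{3b}{10}-1>0,$$
some good pair $(x,y)$ is not long and does not lie in a full component. Let $d\le\ell$ be its depth.

The sets $N(x)$ and $N(y)$ are disjoint and have size $\Delta$, because none of their vertices is wasteful. If they were completely joined, they would form a full component. So there are nonadjacent vertices $t\in N(y)$ and $u\in N(x)$. The only neighbour of $t$ in $D_e$ is $y$, and the only neighbour of $u$ in $D_e$ is $x$.

The class $A(t)$ has depth at most $d+\rho-1$. Starting from it, as long as the current class has depth at least $d$, record its owner and move to the class of the owner's tip. Each owner met in this way is a pair. Indeed, by induction each step is an edge of $\Gamma$ and lowers the depth. So there are at most $\rho$ steps, and we stay within distance $\rho+2$ of $A(y)$, where no class is bad. Do the same starting from $A(u)$.

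Let $F$ consist of $(x,y)$ and the recorded pairs. It has at most $2\rho+1$ links, it is an induced matching by (P1), and its arcs decrease the depth. So $F$ is a linkage. Together with the distinguished link $(x,y)$, the tip $t$ and the spare $u$, it forms a probe of depth $d$. By construction, all bases of this probe have depth less than $d$.

The pairs in $F$ have rank at least $3d$. So if $g'$ has rank at most $3d-1$, then no vertex of $V(F)$ has a neighbour in $D_{g'}$, by (P1). Neither does $t$ or $u$, since $D_{g'}\subseteq D_e\setminus\{x,y\}$. Hence the probe is admissible. This contradiction proves the claim and the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bounded}]
Apply Lemma~\ref{reduce}, and run the local search once for each class. Gadgets have bounded size, so a move can be found in polynomial time by exhaustive search. By Lemmas~\ref{valid}, \ref{potential} and~\ref{growth}, each stage is completed within $O(n\beta^{3L})=n^{O(1)}$ moves.
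\end{proof}

\section{Applications}\label{apps}

We give three examples. The reductions are known, and what is new is that they can now be carried out with no loss in the constants.

\subsection{Hypergraph Matchings}

Let $H$ be an $r$-uniform hypergraph on disjoint sets $P$ and $Q$, where $r\ge2$ and every edge has exactly one vertex in $P$. For $S\subseteq P$, let $\tau(S)$ be the least size of a subset of $Q$ that meets every edge meeting $S$. Haxell~\cite{H95} proved that $H$ has a matching covering $P$ if $\tau(S)>(2r-3)(|S|-1)$ for all nonempty $S\subseteq P$. Annamalai~\cite{Ann} finds such a matching in polynomial time for fixed $r$ and $\epsilon$, with $2r-3+\epsilon$ in place of $2r-3$. For unbounded $r$, Buci\'c, He, Huang and Saranurak~\cite{BHHS} give a polynomial algorithm when this factor is replaced by one of order $r^2$.

\begin{corollary}
Under Haxell's condition, a matching covering $P$ can be found in time $|P|^{O(\log|P|)}$ times a polynomial in the size of $H$. The implied constants do not depend on $r$.
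\end{corollary}
\begin{proof}
Let the vertices of $G$ be the edges of $H$, with two adjacent if they meet in $Q$. Partition them according to their vertex in $P$. An IT is then a matching covering $P$. Suppose that Theorem~\ref{main} gives outcome (2), and let $S\subseteq P$ correspond to $\cB$. A star of $K$ with $j\ge2$ vertices covers at most $1+(r-2)j\le(r-3/2)j$ points of $Q$. The points covered by $D$ meet every edge that meets $S$. So $\tau(S)\le(r-3/2)|D|\le(2r-3)(|S|-1)$, a contradiction.
\end{proof}

\subsection{Strong Colouring}

A {\it strong colouring} is a proper colouring of $G$ in which no colour appears twice in a class. Suppose that $G$ has maximum degree $\Delta$ and that its classes have size at most $3\Delta$. Aharoni, Berger and Ziv~\cite{ABZ} construct a strong $3\Delta$-colouring in at most $n$ steps. The only nonconstructive part of a step is to find an IT containing a given vertex, in a graph of maximum degree at most $\Delta$ with classes of size at least $2\Delta$. The algorithms in~\cite{GH} and~\cite{GHH} use $3\Delta+1$ and $(3+\epsilon)\Delta$ colours, respectively.

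\begin{corollary}
Such a strong $3\Delta$-colouring can be found in time $n^{O(\log n)}$, and in polynomial time for every fixed $\Delta$.
\end{corollary}
\begin{proof}
To find an IT containing $v$, delete the rest of $A(v)$, take $2\Delta$ disjoint copies of what remains, and merge the copies of $v$ into one class. Apply Corollary~\ref{quasi} or Theorem~\ref{bounded}, and keep the copy in which $v$ was chosen.
\end{proof}

\subsection{Reconfiguration}

Two ITs are {\it adjacent} if they differ in one class and their union is independent. For fixed $r$ and $\epsilon$, Hajebi and Haxell~\cite{HH} find in polynomial time, in any $r$-claw-free graph, either a path between two given ITs or a set $\cB$ dominated by at most $(2+\epsilon)|\cB|$ vertices. Combining their reduction with FreeOne gives the following.

\begin{corollary}
Given ITs $T$ and $T'$ of any graph, we can find in time $m^{O(\log m)}n^{O(1)}$ either a path between them, or a nonempty set $\cB$ dominated by at most $2|\cB|$ vertices. The path is always found if all classes have size at least $2\Delta+1$.
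\end{corollary}
\begin{proof}
Let $\cI\ne\emptyset$ be the set of classes in which $T$ and $T'$ differ, and let $W$ be their symmetric difference. Delete $N(W)$, and merge what remains of the classes in $\cI$ into a root $A$, which may be empty. Run $\mathrm{FreeOne}(\emptyset)$ with $M=T\cap T'$. Every swap is a legal step for both ITs. If a vertex is returned, swap it into both, which decreases $|\cI|$, and repeat. If the output is $(\cO,D)$, then $A\in\cO$, and $D\cup W$ dominates $\cB=(\cO\setminus\{A\})\cup\cI$ in $G$. Finally $|D\cup W|\le2(|\cO|-1)+2|\cI|=2|\cB|$.
\end{proof}

\section{Concluding remarks}\label{concl}

Theorem~\ref{main} shows that neither the error $\epsilon$ nor the claw-free condition is needed for quasi-polynomial time. In particular, the search problem in Theorem~\ref{dom} is not hard for PLS or PPAD unless every problem in that class has a quasi-polynomial algorithm.

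The main open question is whether this problem can be solved in polynomial time. In FreeOne the obstacle is that a centre with two blockers gives up its slack when one of them is replaced, and this can happen many times in a single call. Two special cases seem worth separate study. The first is Theorem~\ref{maxdeg} when $\Delta$ is part of the input. Our proof of Theorem~\ref{bounded} gains only one vertex of overlap from each gadget, so its exponent depends on $\Delta$. The second is whether the factor $\log\log n$ in the exponent of Theorem~\ref{near} can be removed for fixed $\epsilon$. It comes from the logarithmic loss in Lemma~\ref{light}.

\begin{thebibliography}{99}
\bibitem{ABZ} R. Aharoni, E. Berger and R. Ziv, Independent systems of representatives in weighted graphs, {\it Combinatorica} 27 (2007).
\bibitem{AHHS} R. Aharoni, R. Holzman, D. Howard and P. Spr\"ussel, Cooperative colorings and independent systems of representatives, {\it Electron. J. Combin.} 22 (2015).
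\bibitem{Ann} C. Annamalai, Finding perfect matchings in bipartite hypergraphs, arXiv:1509.07007.
\bibitem{AKS} C. Annamalai, C. Kalaitzis and O. Svensson, Combinatorial algorithm for restricted max-min fair allocation, arXiv:1409.0607.
\bibitem{BS} N. Bansal and M. Sviridenko, The Santa Claus problem, {\it Proc. STOC} (2006).
\bibitem{BHHS} M. Buci\'c, Z. He, S.-E. Huang and T. Saranurak, Disjoint paths in expanders in deterministic almost-linear time via hypergraph perfect matching, arXiv:2511.02214.
\bibitem{BKO} P. Buys, R. J. Kang and K. Ozeki, Reconfiguration of independent transversals, arXiv:2407.04367.
\bibitem{GHH} A. Graf, D. G. Harris and P. Haxell, Algorithms for weighted independent transversals and strong colouring, arXiv:1907.00033.
\bibitem{GH} A. Graf and P. Haxell, Finding independent transversals efficiently, arXiv:1811.02687.
\bibitem{HH} S. Hajebi and P. Haxell, Efficient reconfiguration of independent transversals, arXiv:2611.18474.
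\bibitem{Har16} D. G. Harris, Lopsidependency in the Moser--Tardos framework: beyond the Lopsided Lov\'asz Local Lemma, arXiv:1610.02420.
\bibitem{Har19} D. G. Harris, Deterministic algorithms for the Lov\'asz Local Lemma: simpler, more general, and more parallel, arXiv:1909.08065.
\bibitem{H95} P. Haxell, A condition for matchability in hypergraphs, {\it Graphs Combin.} 11 (1995).
\bibitem{H01} P. Haxell, A note on vertex list colouring, {\it Combin. Probab. Comput.} 10 (2001).
\bibitem{HS} P. Haxell and T. Szab\'o, Odd independent transversals are odd, {\it Combin. Probab. Comput.} 15 (2006).
\bibitem{HW} P. Haxell and R. Wdowinski, Constructing graphs with no independent transversals, {\it Electron. J. Combin.} 31 (2024).
\bibitem{PS} L. Pol\'a\v cek and O. Svensson, Quasi-polynomial local search for restricted max-min fair allocation, {\it Proc. ICALP} (2012).
\bibitem{ST} T. Szab\'o and G. Tardos, Extremal problems for transversals in graphs with bounded degree, {\it Combinatorica} 26 (2006).
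\end{thebibliography}

\end{document}
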